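\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\Ent}{\mathsf H}
\newcommand{\Inf}{\mathsf I}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}
\title[Free energy of the frustrated hypercube]{The free energy of the fully frustrated hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}
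\begin{document}
\begin{abstract}
A signing of the $n$-cube is fully frustrated if every square is negative.
We determine the limiting free energy of the Ising model on such a signing,
with couplings $\pm1/\sqrt n$, at every temperature. The limit is the one
predicted by Parisi and Potters in 1995. In particular, the model has a
first-order transition from a paramagnet to a crystal.

As a consequence we find, for every $0\le e<1$, the exponential growth rate
of the number of fully frustrated signings with at most
$(n-e\sqrt n)2^{n-2}$ negative edges. The number attaining the frustration
index is $2^{o(2^n)}$.
\end{abstract}
\maketitle

\section{Introduction}
Derrida, Pomeau, Toulouse and Vannimenus~\cite{DPTV1,DPTV2} studied what
frustration does to an Ising model in high dimension when there is no
randomness. Sign the edges of the $n$-cube $Q_n$ so that each square has an
odd number of negative edges. Such a signing is \emph{fully frustrated}.
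Let $A_n$ be its signed adjacency matrix, and put $V=\{0,1\}^n$, $N=2^n$ and
$J=A_n/\sqrt n$. Then $J^2=I$. The partition function at inverse temperature
$\beta$ is
\[
 Z_n(\beta)=\sum_{X\in\{-1,1\}^V}\exp\Bigl(\frac\beta2X\cdot JX\Bigr).
\]
Multiplying the sign of each edge $vw$ by $X_vX_w$ gives a fully frustrated
signing with
\begin{equation}\label{eq:edges}
 \Bigl(n-\frac{X\cdot JX}{N}\sqrt n\Bigr)2^{n-2}
\end{equation}
negative edges, and every fully frustrated signing arises from exactly two
vectors $X$. Thus $Z_n$ is the generating function of the edge sets that
meet every square an odd number of times. How fast does it grow?

At zero temperature this asks for the least value of \eqref{eq:edges}, the
\emph{frustration index} $F_n$. The spectral bound $X\cdot JX\le N$ is
attained when $n$ is a power of four, by a construction of Brass, Harborth
and Nienborg~\cite{BHN}. Wang~\cite[Theorem~1.2]{Wang} recently proved that
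in every dimension
\begin{equation}\label{eq:wang}
 \max_X X\cdot JX=\bigl(1-O(1/n)\bigr)N,
\end{equation}
which settles a conjecture of Parisi and Potters~\cite{PP} on the limiting
ground-state energy.

For positive temperature there is a precise prediction. Let $h(m)$ be the
entropy of a random sign with mean $m$, with natural logarithms, and put
\[
 G(x)=y-1-\tfrac12\log y,\qquad y=y(x)=\tfrac12\bigl(1+\sqrt{1+4x^2}\bigr).
\]
Define
\[
 \varphi_\beta(m)=h(m)+\frac\beta2m^2+\frac12G\bigl(\beta(1-m^2)\bigr),
 \qquad \Phi(\beta)=\max_{0\le m\le1}\varphi_\beta(m).
\]
The high-temperature series sums formally to
$\varphi_\beta(0)$~\cite{DPTV2,PP}. Following the treatment of the cubic
lattice by Yedidia and Georges~\cite{YG}, Parisi and
Potters~\cite[Section~3]{PP} resummed the Thouless--Anderson--Palmer (TAP)
expansion and arrived at $\Phi(\beta)$. A maximizer $m>0$ describes a
crystal, that is, a noisy copy of a ground state. Simulations that cool the
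system do not find this crystal. They show a glass
instead~\cite{MPR}. Our main theorem is that the prediction is nevertheless
correct.

\begin{theorem}\label{thm:main}
For every $\beta>0$,
\[
 \lim_{n\to\infty}2^{-n}\log Z_n(\beta)=\Phi(\beta).
\]
\end{theorem}

\begin{corollary}\label{cor:transition}
There is a number $0<\beta_c<5.64$ such that the limit equals
$\log2+G(\beta)/2$ for $\beta\le\beta_c$ and is larger for $\beta>\beta_c$.
Its derivative jumps at $\beta_c$.
\end{corollary}
Numerically $1/\beta_c\approx0.178$, as computed in~\cite{PP}. The theorem
also counts signings. Put $e_c=G'(\beta_c)\approx0.915$.

\begin{corollary}\label{cor:count}
For $0\le e<1$, the number of fully frustrated signings of $Q_n$ with at most
$(n-e\sqrt n)2^{n-2}$ negative edges is $\exp\bigl((s(e)+o(1))2^n\bigr)$,
where
\[
 s(e)=\inf_{\beta\ge0}\bigl(\Phi(\beta)-\beta e/2\bigr).
\]
We have $s(e)=\log2+\frac14\log(1-e^2)$ for $e\le e_c$, and $s(e)\to0$ as
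$e\to1$. In particular, only $2^{o(2^n)}$ fully frustrated signings have
$F_n+o(\sqrt n\,2^n)$ negative edges.
\end{corollary}

If $J$ is conjugated by a uniformly random orthogonal matrix, one obtains the
random orthogonal model. Its free energy was found at high temperature by
Bhattacharya and Sen~\cite{BS} and Fan and Wu~\cite{FW}, and a recent
preprint treats all temperatures~\cite{OAI}. For deterministic couplings, the
results of Fan, Misiakiewicz, Wang and Wen~\cite{FMWW} and of Montanari and
Ren~\cite{MR} assume a spectral condition that confines them to high
temperature. At low temperature the cube is not a typical rotation of itself.
Ground states as in \eqref{eq:wang} exist for algebraic reasons, and an upper
bound must exclude the possibility that there are exponentially many of them.

For the upper bound we reveal the spins in the order of a random height
function. We show that the adaptive TAP functional of Opper and
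Winther~\cite{OW}, evaluated at the posterior mean, decreases by at least the
information revealed. This could fail if many neighboring means jumped at the
same moment, and the random heights prevent that. The idea is modeled on
spatial coupling in coding theory~\cite{KRU}. For the lower bound we use the
stochastic localization of Eldan, Koehler and Zeitouni~\cite{EKZ}, with an
explicit substitute for the posterior mean in the spirit of El Alaoui,
Montanari and Sellke~\cite{AMS}. In the crystal phase it starts from a ground
state supplied by \eqref{eq:wang}.

Section~\ref{sec:formula} examines $\Phi$ and deduces the corollaries.
Sections~\ref{sec:gauss}, \ref{sec:height} and~\ref{sec:jumps} prepare the
upper bound, which is proved in Section~\ref{sec:upper}.
Section~\ref{sec:lower} proves the lower bound, and
Section~\ref{sec:conclusion} records some open questions.

\section{The variational formula}\label{sec:formula}
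The function $c(x)=G'(x)=x/y(x)$ increases from $0$ to $1$ and satisfies
\begin{equation}\label{eq:c}
 x=\frac{c}{1-c^2},\qquad x(1-c)=\frac c{1+c},\qquad
 x^2c'=\frac{c^2}{1+c^2}.
\end{equation}

\begin{lemma}\label{lem:maximizer}
Let $m$ maximize $\varphi_\beta$, and put $d=1-m^2$ and $c=c(\beta d)$.
If $m=0$, then $\beta<5.64$ and $\beta(1+c)<10.81$. If $m>0$, then
$1/2\le m^2<1$, $c\le\sqrt2-1$ and $c^2/d<1$.
\end{lemma}
\begin{proof}
If $m=0$, then $\varphi_\beta(0)\ge\varphi_\beta(1)$, so
$\beta-G(\beta)\le2\log2$. The left side is increasing and exceeds
$1.387>2\log2$ at $\beta=5.64$. Hence $\beta<5.64$ and
$\beta(1+c)=\beta+y(\beta)-1<10.81$.

Suppose $m>0$. Since $\varphi_\beta'(m)=-\artanh m+\beta m(1-c)$, we have
$m<1$. By \eqref{eq:c}, the conditions $\varphi_\beta'=0$ and
$\varphi_\beta''\le0$ read
\[
 \frac c{1+c}=d\,\frac{\artanh m}{m}\ge d,\qquad
 \frac{2m^2c^2}{d(1+c^2)}\le\frac1{1+c}.
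\]
The first gives $m^2\ge1/(1+c)$. Together they give
$c(1+c)\le c^2/d\le(1+c^2)/2<1$, and so $c\le\sqrt2-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:transition}]
For $m>0$, the derivative of $\varphi_\beta(m)-\varphi_\beta(0)$ in $\beta$
is
\[
 \frac1{2\beta}\Bigl(\beta\bigl(1-c(\beta)\bigr)
 -\beta d\bigl(1-c(\beta d)\bigr)\Bigr),
\]
which is positive by \eqref{eq:c}. Hence the values of $\beta$ for which $0$
is a maximizer form an interval $[0,\beta_c]$. Lemma~\ref{lem:maximizer}
gives $\beta_c<5.64$. Since positive maximizers have $m^2\ge1/2$, we also
have $\beta_c>0$, and there is a positive maximizer at $\beta_c$. The two
maximizers at $\beta_c$ give different derivatives in $\beta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
By \eqref{eq:edges} we must count the vectors with $X\cdot JX\ge eN$. There
are at most $Z_n(\beta)e^{-\beta eN/2}$, which gives the upper bound.

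If the convex function $\Phi$ is differentiable at $\beta$, then by
Theorem~\ref{thm:main} the Gibbs measure concentrates on vectors with
$X\cdot JX/N=2\Phi'(\beta)+o(1)$. Their number is therefore
$\exp((\Phi(\beta)-\beta\Phi'(\beta)+o(1))N)$. Any $0<e<1$ lies in
$[2\Phi'(\beta-),2\Phi'(\beta+)]$ for some $\beta$. Split $Q_n$ into $2^j$
subcubes, with $j$ fixed. They are fully frustrated, and the edges between
them change $X\cdot JX/N$ by at most $j/\sqrt n$. On suitable proportions of
the subcubes, use the vectors belonging to points of differentiability just
below and just above $\beta$. This gives the lower bound. The case $e=0$
follows by monotonicity.

For $\beta\le\beta_c$ we have $2\Phi'(\beta-)=c(\beta)$ and
$G(\beta)-\beta c(\beta)=\frac12\log(1-c(\beta)^2)$, which gives the formula
for $s(e)$. Finally $x-G(x)$ increases from $0$ to $\infty$, so
$\Phi(\beta)-\beta/2\to0$ as $\beta\to\infty$. Hence $s(e)\to0$ as $e\to1$.
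\end{proof}

\section{A Gaussian functional}\label{sec:gauss}
Fix $\beta>0$ and put $B=\beta J$. We identify vectors with diagonal matrices
and apply functions to vectors coordinatewise. The Euclidean norm is
$|\cdot|$, the operator norm is $\|\cdot\|$, and $\Ent$ and $\Inf$ denote
Shannon entropy and mutual information.

Two vertices at distance $j$ are joined by $O(n^{(l-j)/2})$ walks of length
$l$. Consequently a fixed polynomial $P$ in $J$ and bounded diagonal matrices
satisfies
\begin{equation}\label{eq:walks}
 P_{vw}=O\bigl(n^{-\dist(v,w)/2}\bigr).
\end{equation}

Fix $0<\eta<1/4$ and $M\ge1/\eta$. Let
\[
 g(x)=\max_{0<y\le M}(\log y-xy),\qquad
 q(x)=-g'(x)=\frac1{\max(x,1/M)}.
\]
For $D\in[\eta,1+\eta]^V$ define
\[
 R(D)=\min_{\Lambda\in\mathbb R^V}
 \bigl\{\Lambda\cdot D+\tr g(\Lambda-B)\bigr\}-\sum_v\log D_v.
\]
This is twice the Onsager term of~\cite{OW}, with the Gaussian covariance
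capped at $M$. Convexity of $g$ gives
$\tr g(\Lambda-B)\ge\sum_vg(\Lambda_v)$, so the minimum is attained. Let
$\Lambda(D)$ be the minimizer of least norm. It satisfies
\begin{equation}\label{eq:stationary}
 q\bigl(\Lambda(D)-B\bigr)_{vv}=D_v\qquad(v\in V).
\end{equation}
The spectral measure of $\Lambda-B$ at $v$ has mean $\Lambda_v$ and variance
$\beta^2$. By Chebyshev's inequality, $q(\Lambda-B)_{vv}>1+\eta$ if
$\Lambda_v\le-2\beta$, and $q(\Lambda-B)_{vv}<\eta$ if $\Lambda_v\ge L_0$,
for some $L_0=L_0(\beta,\eta,M)$. Thus $\Lambda(D)\in[-2\beta,L_0]^V$.

The minimum is a concave function of $D$ with supergradient $\Lambda(D)$.
Along a segment $D^u=(1-u)D^0+uD^1$ we therefore have
\begin{equation}\label{eq:gradient}
 R(D^1)-R(D^0)=\int_0^1\bigl(\Lambda(D^u)-1/D^u\bigr)\cdot(D^1-D^0)\,du.
\end{equation}

\begin{lemma}\label{lem:range}
We have $0\le R(D)\le\sum_vG(\beta D_v)$.
\end{lemma}
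\begin{proof}
The lower bound follows from $\Lambda_vD_v+g(\Lambda_v)\ge\log D_v$. For the
upper bound take $\Lambda_v=y(\beta D_v)/D_v>\beta$. Odd powers of
$\Lambda^{-1}B$ have trace zero because $Q_n$ is bipartite, and H\"older's
inequality gives $\tr(\Lambda^{-1}B)^{2j}\le\beta^{2j}\tr\Lambda^{-2j}$.
Expanding the logarithm, we obtain
\[
 \tr g(\Lambda-B)\le-N-\log\det(\Lambda-B)
 \le-N-\frac12\sum_v\log(\Lambda_v^2-\beta^2).
\]
Now use $y(x)^2-x^2=y(x)$.
\end{proof}

The function $R$ need not be concave, but it is concave in each coordinate.
That is enough for Jensen's inequality when $D$ cannot be predicted from a
small amount of information. The proof uses a short description of the
gradient, an idea from the nonlinear large deviations of Chatterjee and
Dembo~\cite{CD}.

\begin{lemma}\label{lem:jensen}
For each $n$ let $D\in[\eta,1+\eta]^V$ be random, let $\cF$ be a
$\sigma$-algebra, and put $\bar D=\E[D\mid\cF]$. Suppose that
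\begin{equation}\label{eq:stable}
 \E\bigl|\E[D\mid\cF,W]-\bar D\bigr|^2=o(N)
\end{equation}
for all discrete random variables $W$ with $\Ent(W)=o(N)$. Then
$\E R(D)\le\E R(\bar D)+o(N)$.
\end{lemma}
\begin{proof}
Put $D^u=(1-u)\bar D+uD$. By \eqref{eq:gradient} and boundedness, it suffices
to show for each fixed $u>0$, with $\Lambda=\Lambda(D^u)$, that
\begin{equation}\label{eq:jensen-goal}
 \E\,(\Lambda-1/D^u)\cdot(D^u-\bar D)\le o(N).
\end{equation}

Fix $v$. Let $Q_x$ be $\Lambda-B$ with $\Lambda_v$ replaced by $x$, and put
$f_v(x)=q(Q_x)_{vv}$. We have
\[
 \tr g(Q_x)=\min_{Z\succeq0}\bigl\{M\tr Z-\log\det(Q_x+Z)\bigr\}-N,
\]
where $Q_x+Z$ must be positive definite, and $(Q_x+Z)^{-1}=q(Q_x)$ at the
optimum. For fixed $Z$ the determinant is proportional to $x-\lambda$ for
some number $\lambda$, and
$\min_x\{xd-\log(x-\lambda)\}=\lambda d+1+\log d$. Hence
\[
 d\longmapsto\min_x\{xd+\tr g(Q_x)\}-\log d
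\]
is an infimum of affine functions. The one belonging to the optimal $Z$ for a
given $x$ touches it at $d=f_v(x)$ and has slope $x-1/f_v(x)$. By concavity,
\begin{equation}\label{eq:monotone}
 \Bigl(x-\frac1{f_v(x)}-x'+\frac1{f_v(x')}\Bigr)
 \bigl(f_v(x)-f_v(x')\bigr)\le0.
\end{equation}

Next we describe all the functions $f_v$ with few bits. Fix $\tau>0$.
Approximate $q$ by a polynomial and round the entries of $\Lambda$ to a fixed
finite set. Then on $[-2\beta,L_0]$ each $f_v$ is within $\tau$ of a
polynomial of bounded degree. Its coefficients are sums over closed walks
from $v$, and a walk of length $2j$ contributes $O(n^{-j})$ times a bounded
function of the rounded entries at its other vertices.

Sample each vertex with probability $\rho=1/\log n$. Keep the walks whose
vertices other than $v$ are all sampled, and divide each by the probability
of keeping it. This estimates the coefficients without bias. Only
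$O(n^{j-1})$ closed walks of length $2j$ from $v$ pass through a given other
vertex, so the variances are $O(\rho^{-O(1)}/n)$. Fix a typical sample, and
let $W$ list the rounded entries on it. Then $\Ent(W)=o(N)$, and $W$
determines polynomials $\hat f_v$ for which
$e_v=\sup|\hat f_v-f_v|$ satisfies $\E\sum_ve_v\le(\tau+o(1))N$.

Let $\hat x_v$ minimize $|\hat f_v(x)-\bar D_v|$ on $[-2\beta,L_0]$. Since
$f_v$ takes the value $\bar D_v$, we have
$|f_v(\hat x_v)-\bar D_v|\le2e_v$. Apply \eqref{eq:monotone} to $\Lambda_v$
and $\hat x_v$, using $f_v(\Lambda_v)=D^u_v$. As $f_v$ is bounded above and
away from zero, the left side of \eqref{eq:jensen-goal} is at most
\[
 u\,\E\,(\hat x-1/\bar D)\cdot(D-\bar D)+C\,\E\sum_ve_v,
\]
with $C$ independent of $\tau$. The vector $\hat x-1/\bar D$ has bounded
entries and is determined by $\cF$ and $W$. The first term is therefore
$o(N)$ by \eqref{eq:stable}, and $\tau$ is arbitrary.
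\end{proof}

Call a matrix $K$ \emph{$A$-flat} if $\|K\|\le A$, if
$|K_{vw}|\le An^{-\dist(v,w)/2}$, and if $K_{vw}=0$ unless
$1\le\dist(v,w)\le A$. In the next lemma it is essential that $A$ does not
depend on $M$.

\begin{lemma}\label{lem:flat}
There is a constant $A=A(\beta,\eta)\ge1$ with the following property. For
every $D$ there are an $A$-flat matrix $K$ and an orthogonal projection $\Pi$
of rank at most $2N/M$ such that for all $x,y\in\mathbb R^V$,
\[
 x\cdot\bigl(\Lambda(D)-1/D-B\bigr)x\ge
 -\sum_v\frac{(x_v-y_v)^2}{D_v}-y\cdot Ky
 -\eta\bigl(|x|^2+|y|^2\bigr)-3\beta|\Pi x|^2.
\]
\end{lemma}
\begin{proof}
Put $\Lambda=\Lambda(D)$ and $Q=\Lambda-B$, so that $Q\succeq-3\beta$. Let
$\Pi$ project onto the nonpositive spectrum of $Q$. By
\eqref{eq:stationary}, its rank is at most $2N/M$. Let $Q_+$ be the positive
part of $Q$ and put $C=(Q_++\eta)^{-1}$. Then $C\preceq q(Q)$, so
$C_{vv}\le D_v$. With $\zeta=y/D$,
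\[
 x\cdot(Q+\eta+3\beta\Pi)x\ge x\cdot C^{-1}x\ge2\zeta\cdot x-\zeta\cdot C\zeta.
\]
The matrix $C$ is a fixed continuous function of $(Q+4\beta)^{-1}$, whose
spectrum lies in $[0,1/\beta]$. With $E=(\Lambda+4\beta)^{-1}$ we have
$(Q+4\beta)^{-1}=\sum_{j\ge0}(EB)^jE$ and $\|E\|\le1/(2\beta)$. Hence $C$ is
within $\eta^3/2$ in norm of a polynomial $P$ in $E$ and $B$ whose
coefficients depend only on $\beta$ and $\eta$. Let $K$ be the off-diagonal
part of $D^{-1}PD^{-1}$. It is $A$-flat by \eqref{eq:walks}, and
$\zeta\cdot C\zeta\le\sum_vy_v^2/D_v+y\cdot Ky+\eta|y|^2$. Subtracting
$\sum_vx_v^2/D_v$ gives the claim.
\end{proof}

\section{Revealing the spins by height}\label{sec:height}
Let $X$ have the Gibbs distribution, proportional to $\exp(X\cdot BX/2)$.
Fix an integer $k$. Split the $n$ coordinates into $k$ blocks whose sizes
differ by at most one, and let $\pi_j(v)=\pm1$ be the parity of $v$ in block
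$j$. Independently of $X$, choose $a=(a_1,\ldots,a_k)$ uniformly in $[0,1]^k$
and $p$ uniformly in $[0,\eta]$, and then \emph{pin} each vertex with
probability $p$. The \emph{height} of $v$ is
\[
 z_v=\sum_{j=1}^ka_j\pi_j(v).
\]
Adjacent vertices differ in height by at most $2$.

Let $\cF^0_t$ be generated by these choices and by the spins at all vertices
that are pinned or have height at most $t$. The martingale
$m^0(t)=\E[X\mid\cF_t^0]$ is constant for $t<-k$ and equals $X$ for $t\ge k$.
Let $m^{(j)}_v(t)$ be the conditional mean of $X_v$ when, of these spins, we
use only those in the half $\{w:\pi_j(w)=\pi_j(v)\}$.

\begin{lemma}\label{lem:information}
The following estimates hold.
\begin{enumerate}
\item[(a)] If $W$ is a discrete random variable, $U\subseteq V$ is determined
by $a$, and $0<r\le1$, then
\[
 \E\sum_{v\in U}\bigl(\E[X_v\mid\cF_t^0,W]-m^0_v(t)\bigr)^2
 \le\frac r\eta\,\E|U|+\frac2r\,\Ent(W\mid a).
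\]
\item[(b)] For every positive integer $L$,
\[
 \sum_v\E\bigl(m_v^0(\lceil z_v\rceil-L)-m_v^0(-\infty)\bigr)^2
 \le\frac{5\beta N}{\eta L}.
\]
\item[(c)] For all $j$ and $t$, we have
$\E|m^0(t)-m^{(j)}(t)|^2\le4\beta N/(\eta k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the pinning argument of~\cite{Montanari,RT}. Let $S_\rho$ be an
independent random subset of a set $U$, containing each vertex with
probability $\rho$. For any $\sigma$-algebra $\cG$,
\begin{equation}\label{eq:pinning}
 \int_0^1\sum_{v\in U}\E\bigl(\E[X_v\mid\cG,X_{S_\rho},W]
 -\E[X_v\mid\cG,X_{S_\rho}]\bigr)^2\,d\rho\le2\,\Inf(X_U;W\mid\cG),
\end{equation}
where the set $S_\rho$ is always known. Indeed, the derivative of
$\Inf(X_{S_\rho};W\mid\cG)$ in $\rho$ is
$\sum_v\Inf(X_v;W\mid\cG,X_{S_\rho\setminus v})$, and Pinsker's inequality
bounds the integrand by twice this sum.

For (a), apply \eqref{eq:pinning} to all of $V$ with $\cG=\cF_t^0$. After
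further pinning with some probability $\rho\le r$, the variable $W$ changes
the means by at most $2\Ent(W\mid a)/r$ in expected squared norm. The further
pinning raises $p$ by at most $r$. Since $\E[m^0_v(t)^2\mid a,p]$ is a
nondecreasing function of $p$ with values in $[0,1]$, averaging over $p$
shows that it changes each mean by at most $r/\eta$ in mean square. Adding
the two orthogonal changes proves (a).

For any $U\subseteq V$ let $H_U=\sum_{v\in U,w\notin U}B_{vw}X_vX_w$. Delete
the edges leaving $U$. The resulting Gibbs measure $\mu'$ is a product over
$U$ and its complement, and $H_U$ has mean zero under it. The relative
entropy of the law of $X$ with respect to $\mu'$ is
$\E H_U-\log\E_{\mu'}e^{H_U}$. Hence
\begin{equation}\label{eq:cut}
 \Inf(X_U;X_{V\setminus U})\le\E H_U.
\end{equation}

For (b), condition on $a$ and take $U=\{v:z_v>t\}$. Let $n_t$ count the
vertices with $|z_v-t|\le2$. Since $\|B\|=\beta$, we have
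$H_U\le\beta n_t/2$. Apply \eqref{eq:pinning} to the original pinning, with
$W=X_{V\setminus U}$ and trivial $\cG$. Both $\cF^0_{-\infty}$ and $\cF^0_t$
lie between the two conditionings, so
\[
 \E\sum_{z_v>t}\bigl(m^0_v(t)-m^0_v(-\infty)\bigr)^2\le\beta\,\E n_t/\eta.
\]
Sum over integers $t$, using $\sum_tn_t\le5N$. For each $v$, the $L$ times
$\lceil z_v\rceil-L,\ldots,\lceil z_v\rceil-1$ occur on the left, and the
first contributes the least.

For (c), let $U$ be either half determined by $\pi_j$. A permutation of the
coordinates carries the signing to an equivalent one, so all directions have
the same expected energy. Thus $\E H_U\le\beta N/k$. Apply \eqref{eq:pinning}
with $W=X_{V\setminus U}$ and with $\cG$ generated by the spins in $U$ of
height at most $t$. Conditioning on part of $X_U$ can only decrease the
information in \eqref{eq:cut}.
\end{proof}

An \emph{interval of level $\ell$} has the form
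$T=(T^-,T^+]=(j2^{-\ell},(j+1)2^{-\ell}]$. Fix a finest level $\ell_*$. From
now on all times are multiples of $2^{-\ell_*}$. For fixed $k$ only finitely
many of them matter.

\begin{lemma}\label{lem:saturate}
Every sequence of dimensions has a subsequence along which there is a
variable $W_*$ with $\Ent(W_*)=o(N)$ and the following properties. Let
$\cF_t$ be generated by $\cF_t^0$ and $W_*$, and put $m(t)=\E[X\mid\cF_t]$.
Then Lemma~\ref{lem:information} holds for $\cF_t$ and $m$ with an additional
error $o(N)$. Moreover, \eqref{eq:stable} holds for $D=1+\eta-m(t)^2$ and
$\cF=\cF_s$ whenever $s\le t$.
\end{lemma}
\begin{proof}
Consider the bounded quantity
$N^{-1}\sum_{s\le t}\E|\E[m^0(t)^2\mid\cF^0_s,W]|^2$, with
$|s|,|t|\le k+1$. Take the supremum of its upper limits over all sequences
$W$ of entropy $o(N)$. By a diagonal argument, some $W_*$ attains this
supremum along a subsequence. Adjoining another such $W$ then changes each
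conditional expectation by $o(N)$ in expected squared norm. By
Lemma~\ref{lem:information}(a) we have $\E|m(t)-m^0(t)|^2=o(N)$, and all the
assertions follow.
\end{proof}

For a process $Y$ write $Y_T=Y(T^+)-Y(T^-)$, with coordinates $Y_T(v)$, and
put $\Delta_T=m(T^+)-m(T^-)$. The \emph{mass} of a martingale $Y$ in
$\mathbb R^V$ is $N^{-1}\sum_T\E|Y_T|^2$. It is the same for every partition
of time, and $m$ has mass at most one. We use two standard inequalities. The
quadratic variation of a real martingale bounded by one has all moments
bounded, by Burkholder's inequality. For nonnegative variables $x_i$ and a
filtration $(\cG_i)$, the dual form of Doob's inequality gives
\begin{equation}\label{eq:doob}
 \Bigl\|\sum_i\E[x_i\mid\cG_i]\Bigr\|_{L^j}\le j\Bigl\|\sum_ix_i\Bigr\|_{L^j}.
\end{equation}

Fix $L$ and a level at most $\ell_*$, whose intervals we call \emph{fine} and
denote by $i$. The \emph{window} of $v$ is
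$(\lceil z_v\rceil-L,\lceil z_v\rceil]$. A fine interval is \emph{active} at
$v$ if it lies in this window and $|z_v|\le k^{2/3}$. Put
\[
 x_i(v)=\sum_wn^{-\dist(v,w)}\Delta_i(w)^2,
\]
where $w$ runs over the vertices with $1\le\dist(v,w)\le A$ at which $i$ is
active. The next lemma says that nearby means move at different times.

\begin{lemma}\label{lem:apart}
Let $T$ run over the intervals of one level, of length $\varepsilon$ at least
that of the fine intervals. Then
\[
 \sum_T\sum_v\E\Bigl(\sum_{i\subseteq T}x_i(v)\Bigr)^2
 \le\bigl(C\varepsilon+o(1)\bigr)N,
\]
where $C$ is absolute and $o(1)$ tends to zero as $n\to\infty$ and then
$k\to\infty$.
\end{lemma}
\begin{proof}
Let $b_T(w)$ be the sum of $\Delta_i(w)^2$ over the fine intervals in $T$
that are active at $w$. Write $\oplus$ for addition modulo two and $|y|_1$
for Hamming weight. The left side equals
\[
 \sum_{1\le|y|_1,|y'|_1\le A}n^{-|y|_1-|y'|_1}
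 \sum_w\sum_T\E\,b_T(w)\,b_T(w\oplus y\oplus y').
\]
The weights have bounded sum, and each inner double sum is $O(N)$. If
$y\oplus y'$ has even weight in every block, then two of the ones of $y$ and
$y'$ lie in the same block. Such pairs have total weight $O(1/k)$. For any
other pair, choose a block $j$ in which $y\oplus y'$ has odd weight. Then $w$
and $w'=w\oplus y\oplus y'$ lie in opposite halves for $\pi_j$.

Replace $m$ by $m^{(j)}$ in the inner sum. Each vertex has a bounded number
of active intervals, and only $O(k^{2/3})$ times occur in all. By
Lemma~\ref{lem:information}(c) and Cauchy--Schwarz, the change is
$O(k^{-1/6}N)+o(N)$, with a constant depending on $\beta,\eta,L,\ell_*$.
After this replacement we may drop the restriction to active intervals.

Condition on $X$, on the pinned set, on all entries of $a$ other than $a_j$,
and on $a_j$ modulo the fine length. Increasing $a_j$ raises every height in
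one half and lowers every height in the other by the same amount. The two
sequences of fine increments of $m_w^{(j)}$ and $m_{w'}^{(j)}$ are therefore
fixed, except that $a_j$ translates them in opposite directions. A given term
of each falls into a common interval $T$ with probability at most
$2\varepsilon$. So the sum over $T$ has expectation at most $2\varepsilon$
times the expected product of the two quadratic variations.
\end{proof}

\section{Jumps of the posterior mean}\label{sec:jumps}
In the proof of the upper bound, an increment $\Delta$ of a mean $m_v$ will
cost $\Delta^2/(2D_v)$. If $\Delta$ is small, the decrease of $h(m_v)$ pays
for it. We shall remove the large increments by taking them as the vector $y$
in Lemma~\ref{lem:flat}. For this we must show that they hardly interact.

For an interval $T$ and $0\le u\le1$, put
\[
 D_T^u=1+\eta-m(T^-)^2-u\,\E[\Delta_T^2\mid\cF_{T^-}].
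\]
This vector lies in $[\eta,1+\eta]^V$. In this section $C$ denotes constants
depending only on $\beta$ and $\eta$.

\begin{proposition}\label{prop:jumps}
Let $0<\delta<\eta/8$. There is a level $\ell_*$ such that the following
holds if $k$, and then $n$ in the subsequence of Lemma~\ref{lem:saturate},
are large enough. There are a level at most $\ell_*$, with intervals $T$, and
a martingale $Y$ of mass at most one, with two properties.
\begin{enumerate}
\item[(a)] For every $0\le u\le1$,
\[
 \sum_v\E\,h\bigl(m_v(-\infty)\bigr)
 -\sum_T\sum_v\E\,\frac{(\Delta_T(v)-Y_T(v))^2}{2D_T^u(v)}
 \ge\Ent(X\mid\cF_{-\infty})-C\delta N.
\]
\item[(b)] If each $K_T$ is an $\cF_{T^-}$-measurable $A$-flat matrix, then
$\sum_T\E\,Y_T\cdot K_TY_T\le C\delta N$.
\end{enumerate}
\end{proposition}

We choose time scales twice by the following device. Take a real martingale
on a grid of times, and a threshold $\tau$. Put a \emph{mark} on a step
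whenever the martingale ends it more than $\tau$ away from its value after
the previous mark, or from its initial value if there is none. On a stretch
without marks it varies by at most $2\tau$. For a vector martingale of mass
$\mu$, the coordinates have at most $\mu N/\tau^2$ marks in expectation.

Given two levels, a \emph{split} is a pair of consecutive marks of one
coordinate that lie in the same interval of the coarser level and in
different intervals of the finer one. In a chain $\ell_0<\cdots<\ell_r$, a
pair is a split for at most one choice of consecutive levels. Hence some two
consecutive levels have at most $\mu N/(r\tau^2)$ splits in expectation. If a
coordinate has no split in an interval of the coarser level, then all its
marks there lie in one interval of the finer level.

\subsection{The scales and the martingale}
Put $L=\lceil5\beta/(\eta\delta^2)\rceil$. Define $\gamma_0=\delta$ and
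$\gamma_{j+1}=\gamma_j^8$, and let $\tau=\gamma_{\lceil\delta^{-2}\rceil}$.
Let $F(\ell)>\ell$ be a function that depends only on $\beta,\eta,\delta$ and
will be specified at the end of the section. Let $F^*$ be its
$\lceil A^2\tau^{-3}\rceil$-fold iterate. Form the chain of levels
$0,F^*(0),F^*(F^*(0)),\ldots$ with $\lceil\tau^{-3}\rceil$ steps, and let
$\ell_*$ be its last term.

Mark $m$ at level $\ell_*$ with threshold $\tau$. Choose consecutive levels
of the chain with at most $\tau N$ splits in expectation. Their intervals are
the \emph{coarse} intervals $T$ and the fine intervals $i$. Then choose
$\gamma=\gamma_j$, with $\tau\le\gamma^8$, so that the fine increments with
$\gamma^8<|\Delta_i(v)|\le\gamma$ have expected sum of squares at most
$\delta^2N$.

Call $\Delta_i(v)$ \emph{large} if $|\Delta_i(v)|>\gamma$ and $i$ is active
at $v$, and \emph{small} if $|\Delta_i(v)|\le\gamma^8$. Separate the large,
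the small and the remaining increments, and subtract from each kind its
conditional mean given $\cF_{i^-}$. This gives martingales with
\[
 \Delta_i=Y_i+S_i+S_i'.
\]
Both $Y$ and $S$ have mass at most one. The average of $z_v^2$ is at most
$k$, so at most $k^{-1/3}N$ vertices have $|z_v|>k^{2/3}$. With
Lemma~\ref{lem:information}(b), this shows that $S'$ has mass at most
$3\delta^2$. A large increment is at most its square divided by $\gamma$, so
\eqref{eq:doob} gives
\begin{equation}\label{eq:variation}
 \E\Bigl(\sum_i|Y_i(v)|\Bigr)^j\le C\gamma^{-j}\qquad(j=1,3).
\end{equation}

\begin{lemma}\label{lem:small}
Fix $v$ and a coarse interval $T$. Let $\sigma$ be a stopping time taking
fine times in $[T^-,T^+]$ as values. Given $\cF_\sigma$, the expected sum of
squares of the small increments of $m_v$ in $(\sigma,T^+]$ is at most
\[
 16\gamma^8+4\,\PP(m_v\text{ has a split in }T\mid\cF_\sigma).
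\]
\end{lemma}
\begin{proof}
Put $\theta=\gamma^8$. Let $\sigma'$ be the first fine time after $\sigma$
with $|m_v-m_v(\sigma)|>2\theta$, or $T^+$ if there is none. Let $f$ be the
convex function equal to $x^2$ on $[-3\theta,3\theta]$ and continued along
its tangents. Apply it to $m_v-m_v(\sigma)$. The small increments up to
$\sigma'$ contribute at most the expectation of
$f(m_v(\sigma')-m_v(\sigma))$, which is at most $12\theta$.

If $\sigma'<T^+$, there is a mark in $(\sigma,\sigma']$. Without a split there
is then no mark in $(\sigma',T^+]$, so $|m_v(T^+)-m_v(\sigma')|\le2\tau$. The
increments after $\sigma'$ thus contribute at most $4\tau^2$ plus four times
the probability of a split.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:jumps}(a)]
Since $D_T^u\ge\eta$, replacing $\Delta_T-Y_T$ by $S_T$ costs at most
$C\delta N$. The conditional variance of $S_T(v)$ is at most the expected sum
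of squares of the small increments in $T$.

Fix $v$ and $T$. Put $\sigma=T^-$ if $z_v\in T$ or if
$\E[\Delta_T(v)^2\mid\cF_{T^-}]>\eta/4$. Otherwise let $\sigma$ be the first
fine time with $|m_v-m_v(T^-)|>\eta/8$, or $T^+$ if there is none. The
expected number of pairs $(v,T)$ with $\sigma<T^+$ is at most $CN$. By
Lemma~\ref{lem:small}, the small increments after these times cost at most
$C(\gamma^8+\tau)N$ in all.

A small increment before $\sigma$ moves $m_v$ through points $x$ within
$\eta/4$ of $m_v(T^-)$. There $-1/h''(x)=1-x^2\le D_T^u(v)$. Hence
\[
 h(m_v(i^-))+h'(m_v(i^-))\Delta_i(v)-h(m_v(i^+))
 \ge\frac{\Delta_i(v)^2}{2D_T^u(v)}.
\]
The left side is nonnegative for every increment. When $z_v\notin T$, the
expected decrease of $h(m_v)$ over $T$ therefore pays for the small
increments before $\sigma$.

The decreases over the intervals containing $z_v$ have not been used. Their
sum is $\E\sum_T\sum_{z_v\in T}h(m_v(T^-))$. By the chain rule and
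subadditivity of entropy, this is at least $\Ent(X\mid\cF_{-\infty})$.
\end{proof}

\subsection{Large increments do not interact}
The idea for part (b) is as follows. An interaction would make $K_TY$ jump
together with $Y$. By Lemma~\ref{lem:apart}, the jumps of $K_TY$ can be read
from a sparse sample of the jumps of $Y$. That sample carries too little
information to predict $X$.

\begin{proof}[Proof of Proposition~\ref{prop:jumps}(b)]
Put $U_i=K_TY_i$ for $i\subseteq T$. This defines a martingale $U$ of mass at
most $A^2$. Let $\alpha=\gamma^2$, and mark $U$ on the fine grid with
threshold $\alpha^3$. The iterates of $F$ form a chain from the coarse level
to the fine one. Choose consecutive levels $\ell,F(\ell)$ in it with at most
$\alpha^3N$ splits in expectation. Denote their intervals by $T_1,T_2$ and
their lengths by $\varepsilon_1,\varepsilon_2$. By orthogonality of
increments,
\[
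 \sum_T\E\,Y_T\cdot K_TY_T=\sum_{T_1}\E\,Y_{T_1}\cdot U_{T_1}.
\]
Let $\psi$ be the odd continuous function that vanishes on $[0,\alpha]$, is
linear on $[\alpha,2\alpha]$, equals $x$ on $[2\alpha,1/\alpha]$, and is
constant beyond. It is $2$-Lipschitz.

\emph{Step 1: truncation.} For each coordinate of the increments over $T_1$,
\[
 |YU-\Delta\psi(U)|\le2\alpha|Y|+2\alpha U^2+|S+S'|\,|U|\,\one_{|U|>\alpha}.
\]
Sum over $v$ and $T_1$ and take expectations. The first two terms give
$C\gamma N$ by \eqref{eq:variation}, and $S'$ gives $C\delta N$ by
Cauchy--Schwarz. In each coarse interval, stop each coordinate of $S$ when it
has moved by more than $\gamma^3$. The stopped part has increments at most
$6\gamma^3$, and $|U|\one_{|U|>\alpha}\le U^2/\alpha$, so it gives
$C\gamma N$. There are at most $\gamma^{-6}N$ stops in expectation. By
Lemma~\ref{lem:small}, the rest of $S$ has mass at most $16\gamma^2+4\tau$,
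so it also gives $C\gamma N$. It remains to bound
$\sum_{T_1}\E\,\Delta_{T_1}\cdot\psi(U_{T_1})$.

\emph{Step 2: passing to shorter intervals.} We claim that
\begin{equation}\label{eq:gap}
 \sum_{T_1}\sum_v\E\Bigl|\psi(U_{T_1}(v))
 -\sum_{T_2\subseteq T_1}\psi(U_{T_2}(v))\Bigr|\le C\alpha N.
\end{equation}
An interval $T_2$ without marks contributes zero. If there is no split in
$T_1$, at most one $T_2$ has marks, and its increment is within $4\alpha^3$
of $U_{T_1}(v)$. The difference is then at most $8\alpha^3$, and it vanishes
unless $|U_{T_1}(v)|>\alpha/2$. These cases give at most $32\alpha A^2N$. If
there are $j\ge1$ splits, the difference is at most $(j+2)/\alpha$. These
cases give at most $3\alpha^2N$.

\emph{Step 3: sampling.} Put $\theta=\gamma^9$. Obtain $\tilde Y_{T_2}(v)$ by
rounding $Y_{T_2}(v)$ toward zero to a multiple of $\theta$, except that it is
zero if $|Y_{T_2}(v)|>1/\theta$. Then
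\[
 |Y-\tilde Y|^2\le\theta(|Y|+|Y|^3),\qquad\tilde Y^2\le|Y|/\theta.
\]
Let $\chi\in\{0,1\}^V$ have independent entries of mean
$\rho=\varepsilon_2^{1/4}$, independent of everything else. For
$T_2\subseteq T$ put
\[
 \tilde U_{T_2}=K_T\tilde Y_{T_2},\qquad
 \hat U_{T_2}=\rho^{-1}K_T(\chi\tilde Y_{T_2}).
\]
By \eqref{eq:variation}, $\sum_{T_2}\E|U_{T_2}-\tilde U_{T_2}|^2\le C\gamma^6N$.
Below, $C'$ denotes constants that may also depend on $\delta$, but not on
$F$ or $k$. Averaging over $\chi$, and then using flatness, \eqref{eq:doob}
and Lemma~\ref{lem:apart}, we obtain
\begin{align*}
 \sum_{T_2,v}\E\bigl(\hat U_{T_2}(v)-\tilde U_{T_2}(v)\bigr)^4
 &\le4\rho^{-3}\sum_{T_2,v}
 \E\Bigl(\sum_w(K_T)_{vw}^2\tilde Y_{T_2}(w)^2\Bigr)^2\\
 &\le C'\rho^{-3}\sum_{T_2,v}\E\Bigl(\sum_{i\subseteq T_2}x_i(v)\Bigr)^2
 \le\bigl(C'\varepsilon_2^{1/4}+o(1)\bigr)N.
\end{align*}
For real $x$ and $e$,
\[
 |\psi(x+e)-\psi(x)|\le2|e|\bigl(\one_{|x|>\alpha/2}+\one_{|e|>\alpha/2}\bigr).
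\]
In expectation, at most $4A^2N/\alpha^2$ of the numbers $U_{T_2}(v)$ exceed
$\alpha/2$ in absolute value, and the same holds for $\tilde U$. H\"older's
inequality, applied to the two errors in turn, gives
\begin{equation}\label{eq:sample}
 \sum_{T_2,v}\E\bigl|\psi(U_{T_2}(v))-\psi(\hat U_{T_2}(v))\bigr|
 \le\bigl(C\gamma+C'\varepsilon_2^{1/16}+o(1)\bigr)N.
\end{equation}
Let $\omega_{T_1}$ be the vector
$\sum_{T_2\subseteq T_1}\psi(\hat U_{T_2})$ with its entries clipped to
$[-1/\alpha,1/\alpha]$. Since $|\Delta_{T_1}(v)|\le2$, estimates
\eqref{eq:gap} and \eqref{eq:sample} allow us to replace $\psi(U_{T_1})$ by
$\omega_{T_1}$.

\emph{Step 4: the sample predicts nothing.} Let $W_{T_1}$ list the integers
$\chi_w\tilde Y_{T_2}(w)/\theta$, where $T_2\subseteq T_1$ and the window of
$w$ contains $T_1$. Together with $\cF_{T_1^-}$, it determines
$\omega_{T_1}$. All the lists together contain $LN/\varepsilon_2$ integers,
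and their absolute values have expected sum at most $C'\rho N$. An integer
variable $x$ has entropy at most $\lambda\E|x|+4e^{-\lambda}$ for every
$\lambda\ge1$. Taking $\lambda=2\log(1/\varepsilon_2)$ gives
\[
 \sum_{T_1}\Ent(W_{T_1}\mid a)\le C'\varepsilon_2^{1/5}N.
\]
The vector $\omega_{T_1}$ is supported on the vertices whose heights are
within $L+2A$ of $T_1$. These sets have total size at most
$C'N/\varepsilon_1$. Since $\omega_{T_1}$ is determined by $\cF_{T_1^+}$ and
$\chi$,
\[
 \E\,\Delta_{T_1}\cdot\omega_{T_1}
 =\E\,\bigl(\E[X\mid\cF_{T_1^-},W_{T_1}]-m(T_1^-)\bigr)\cdot\omega_{T_1}.
\]
Apply Cauchy--Schwarz and Lemma~\ref{lem:information}(a) with
$r=\varepsilon_2^{1/10}$. The sum over $T_1$ is at most
$(C'\varepsilon_2^{1/20}/\varepsilon_1+o(1))N$.

Finally choose $F$ so that $C'2^{\ell-F(\ell)/20}\le\delta$ for every
$\ell\ge0$. All the errors are then at most $C\delta N$ for large $k$ and
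$n$.
\end{proof}

\section{The upper bound}\label{sec:upper}
\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Take a sequence of dimensions along which $N^{-1}\log Z_n(\beta)$ tends to
its upper limit. Fix $\eta$, then $\delta$, then $k$, and pass to a
subsequence on which Proposition~\ref{prop:jumps} holds. For $M\ge1/\eta$ and
$m\in[-1,1]^V$ define
\[
 \Psi(m)=\tfrac12\,m\cdot Bm+\tfrac12R(1+\eta-m^2).
\]

Fix a coarse interval $T$. The conditional mean of $1+\eta-m(T^+)^2$ given
$\cF_{T^-}$ is $D_T^1$. By Lemmas~\ref{lem:jensen} and~\ref{lem:saturate},
and then \eqref{eq:gradient},
\begin{align*}
 2\,\E\bigl[\Psi(m(T^-))-\Psi(m(T^+))\bigr]
 &\ge\E\bigl[R(D_T^0)-R(D_T^1)-\Delta_T\cdot B\Delta_T\bigr]-o(N)\\
 &=\int_0^1\E\,\Delta_T\cdot\bigl(\Lambda(D_T^u)-1/D_T^u-B\bigr)\Delta_T\,du-o(N).
\end{align*}
Apply Lemma~\ref{lem:flat} with $D=D_T^u$, $x=\Delta_T$ and $y=Y_T$. The
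resulting matrices $K$ and $\Pi$ are $\cF_{T^-}$-measurable.

We first dispose of $\Pi$. The ball of radius $2\sqrt N$ in its range has a
$(\sqrt N/M)$-net with at most $(5M)^{2N/M}$ points. Let $w$ be the point
nearest to $\Pi\Delta_T$, and let $W$ be its index. Then
\[
 \E|\Pi\Delta_T|^2\le\frac{2N}M
 +\E\,w\cdot\bigl(\E[X\mid\cF_{T^-},W]-m(T^-)\bigr).
\]
By Lemma~\ref{lem:information}(a), this is at most $(\epsilon_M+o(1))N$, where
$\epsilon_M\to0$ as $M\to\infty$. The number of coarse intervals that matter
is bounded independently of $M$ and $n$. We fix $M$ so large that these terms
sum to at most $\delta N$.

Now sum over $T$ and use both parts of Proposition~\ref{prop:jumps}. With
$m=m(-\infty)$, we obtain
\[
 \E\Bigl[\sum_vh(m_v)+\Psi(m)\Bigr]
 \ge\Ent(X\mid\cF_{-\infty})+\E\Psi(X)-\bigl(\eta+C\delta+o(1)\bigr)N.
\]
By Lemma~\ref{lem:range}, $\|B\|=\beta$ and $G'\le1$, the left side is at most
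\[
 \E\sum_v\bigl(\varphi_\beta(|m_v|)+\beta\eta/2\bigr)
 \le\bigl(\Phi(\beta)+\beta\eta/2\bigr)N.
\]
On the right, $\Psi(X)\ge X\cdot BX/2$ and
$\Ent(X\mid\cF_{-\infty})\ge\Ent(X)-\eta N-o(N)$. Since
$\log Z_n(\beta)=\Ent(X)+\E\,X\cdot BX/2$, it follows that
\[
 \limsup_{n\to\infty}N^{-1}\log Z_n(\beta)
 \le\Phi(\beta)+(2+\beta/2)\eta+C\delta.
\]
Let $\delta\to0$ and then $\eta\to0$.
\end{proof}

\section{The lower bound}\label{sec:lower}
Let $m_0$ maximize $\varphi_\beta$. We shall build a martingale of
magnetizations while the effective inverse temperature $b=\beta-t$ falls from
$\beta$ to zero. We first describe the limiting law of one coordinate.

\subsection{A scalar process}
Let $\mu(\gamma)$ solve $d\mu=(1-\mu^2)\,d\mathsf B_\gamma$ with
$\mu(0)=m_0$, where $\mathsf B$ is a Brownian motion. Let $d$ and $\sigma^2$
be the mean and variance of $D=1-\mu^2$. It\^o's formula gives
\begin{equation}\label{eq:ito}
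 d'(\gamma)=-\E D^2,\qquad\bigl(\E h(\mu)\bigr)'(\gamma)=-d/2.
\end{equation}
With $c=c(bd)$ and $\kappa=c^2\sigma^2/d^2$, define $\gamma(t)$ by
\begin{equation}\label{eq:ode}
 \dot\gamma=\frac{(1+c)^2}{1-\kappa},\qquad\gamma(0)=0.
\end{equation}

\begin{lemma}\label{lem:ode}
Equation~\eqref{eq:ode} has a solution on $[0,\beta]$ along which
$\sup\kappa<1$.
\end{lemma}
\begin{proof}
It suffices to bound $\kappa$ away from $1$ for as long as the solution
exists. By \eqref{eq:c} we have $c^2/d=bc(1-c^2)$.

Suppose $m_0>0$. Both $b$ and $c$ decrease with $t$, and $c<1/\sqrt3$ by
Lemma~\ref{lem:maximizer}. Hence $c^2/d$ decreases. It starts below $1$ by the
same lemma, and $\kappa\le c^2/d$.

Suppose $m_0=0$, and put $u=b(1+c)$. By \eqref{eq:c} and \eqref{eq:ito},
\[
 \dot u=-(1+c)-\frac{c(1-c^2)+(\kappa+c^2)\dot\gamma}{1+c^2}=-\dot\gamma.
\]
Lemma~\ref{lem:maximizer} now gives $u<10.81-\gamma$, and
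$c^2/d=uc(1-c)\le u/4$. Put $\lambda=\E D^2/d=-d'/d$. Then
$\kappa\le(10.81-\gamma)(\lambda-d)/4$. By compactness, it suffices to prove
\begin{equation}\label{eq:numeric}
 \lambda(\gamma)<d(\gamma)+\frac4{10.81-\gamma}\qquad(0\le\gamma<10.81).
\end{equation}

Here $|\mu(\gamma)|$ has the law of $|\tanh(\gamma+\sqrt\gamma Z)|$, with $Z$
standard normal. Symmetrizing and taking the Fourier transform of $\sech$
gives
\[
 d=e^{-\gamma/2}\,\E\sech(\sqrt\gamma Z)
 =\tfrac12e^{-\gamma/2}\int_{\mathbb R}\sech(\pi\omega/2)\,
 e^{-\gamma\omega^2/2}\,d\omega.
\]
Since $\sech x\ge e^{-x^2/2}$, the right side of \eqref{eq:numeric} is at
least the convex function
\[
 f(\gamma)=\frac{e^{-\gamma/2}}{\sqrt{2\gamma/\pi+\pi/2}}+\frac4{10.81-\gamma}.
\]

Let $\langle\cdot\rangle$ denote the average with respect to the integrand
above, and put $x=\pi\omega/2$. Then
$\lambda=(1+\langle\omega^2\rangle)/2$. Integration by parts gives
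\[
 1=\gamma\langle\omega^2\rangle+\langle x\tanh x\rangle,\qquad
 3\langle\omega^2\rangle\ge\gamma\langle\omega^4\rangle.
\]
The function $x\tanh x-\omega^2$ has average zero when $\gamma=0$. As
$|\omega|$ grows it changes sign once, from positive to negative. Hence
$\langle x\tanh x\rangle\ge\langle\omega^2\rangle$ for all $\gamma\ge0$.
Also $\tanh x\ge x/(1+x^2/3)$ for $x\ge0$, so Cauchy--Schwarz gives
\[
 \langle x\tanh x\rangle\ge
 \frac{\langle x^2\rangle^2}{\langle x^2\rangle+\langle x^4\rangle/3}
 \ge\frac{\langle x^2\rangle}{1+\pi^2/(4\gamma)}.
\]
These two estimates give the convex upper bounds
\[
 \lambda\le\frac12+\frac1{2\gamma+2},\qquad
 \lambda\le\frac12+\frac1{4\gamma}+\frac1{4\gamma+2\pi^2}.
\]
We use the first on $[0,1.5]$ and the second beyond. The linear functions in
the table lie below the tangents to $f$ at $1$, $2$, $2.5$ and $3$,
respectively.
\[
\begin{array}{c|c|c}
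 \text{interval}&\text{lower bound for }f&
 \text{upper bounds at the endpoints}\\ \hline
 {[0,\,1.5]}&1.037-0.222\gamma&1.000,\quad0.700\\
 {[1.5,\,2.25]}&0.836-0.082\gamma&0.706,\quad0.646\\
 {[2.25,\,3]}&0.739-0.039\gamma&0.646,\quad0.615\\
 {[3,\,10.81]}&0.647-0.006\gamma&0.615,\quad0.540
\end{array}
\]
In each row the linear function exceeds the convex upper bound at both
endpoints, and hence on the whole interval. This proves \eqref{eq:numeric}.
\end{proof}

\subsection{The process on the cube}
Say that a random vector has \emph{asymptotically independent} entries of law
$\nu$ if, for each $j$, its entries at $j$ distinct vertices converge in law
to $\nu^{\otimes j}$, uniformly in the vertices.

\begin{lemma}\label{lem:free}
Let $D\in[0,1]^V$ have asymptotically independent entries of law $\nu$, with
mean $d$ and variance $\sigma^2$. Put $D^\circ=D-d$ and $J_l=J(D^\circ J)^l$.
For every continuous $f$,
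\[
 (J_l)_{vv}\to0,\qquad
 \bigl(J_jf(D)J_l\bigr)_{vv}\to\one_{j=l}\,\sigma^{2l}\int f\,d\nu
\]
in $L^2$, uniformly in $v$.
\end{lemma}
\begin{proof}
We first show that $(Jf_1(D)J\cdots f_l(D)J)_{vv}\to0$ when every $f_j$ has
mean zero under $\nu$. Its square is a sum over pairs of closed walks of
length $l+1$ from $v$, with weights $O(n^{-l-1})$. The pairs that use some
direction more than twice number $O(n^l)$. In any other pair the two walks use
disjoint sets of directions. Consider the vertex that the first walk reaches
when it uses a new direction for the last time. Every later step approaches
$v$, so this vertex is visited only once by the pair. The expectation of the
term therefore tends to zero, uniformly over these $O(n^{l+1})$ pairs.

This proves the first limit, and the second when $f$ has mean zero. For $f=1$
use $J^2=I$. It gives $J_0J_0=I$, $J_jJ_0=J_{j-1}D^\circ$ and
$J_jJ_l=J_{j-1}(D^\circ)^2J_{l-1}$ for $j,l\ge1$. The result follows by
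induction.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Put $\Sigma=I+J$, which is positive semidefinite. Fix large integers $r$ and
$k$, and put $\varepsilon=\beta/k$. Let $\zeta_0,\ldots,\zeta_{k-1}$ be
independent centered Gaussian vectors with covariance $\varepsilon\Sigma$. By
\eqref{eq:wang} there is a sign vector $s$ with $s\cdot Js=(1-o(1))N$.

We define a martingale $m^0,\ldots,m^k$, starting from $m^0=m_0s$. Suppose
that the numbers $s_vm^j_v$ are asymptotically independent. Let
$D=(1-(m^j)^2)_+$, with limiting mean $d$ and variance $\sigma^2$. Put
$b=\beta-j\varepsilon$, $c=c(bd)$, $\xi=b(1-c^2)=c/d$ and
$\kappa=\xi^2\sigma^2$. Define
\[
 \Xi=\sum_{l=0}^r\xi^{l+1}J_l,\qquad L=I+\Xi D,\qquad
 C=DL=L^{\mathsf T}D,\qquad m^{j+1}=m^j+C\zeta_j.
\]
Since $JD^\circ J_l=J_{l+1}$, $JJ_0=I$ and $JJ_l=D^\circ J_{l-1}$ for
$l\ge1$, we have
\begin{equation}\label{eq:resolvent}
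 JL^{\mathsf T}=cL^{\mathsf T}+\Xi/b+E,\qquad
 E=\xi^{r+1}(J_{r+1}-cD^\circ J_r).
\end{equation}
By Lemma~\ref{lem:free}, the diagonal entries of
$L\Sigma L^{\mathsf T}=(1+c)LL^{\mathsf T}+L\Xi/b+LE$ converge in $L^2$ to a
constant $\Gamma$. If $\kappa$ is bounded away from $1$, then
\[
 \Gamma=\frac{(1+c)(1+c^2)+c(1-c^2)}{1-\kappa}+O(\kappa^r)
 =\frac{(1+c)^2}{1-\kappa}+O(\kappa^r).
\]

Given the past, $C\zeta_j$ is Gaussian with covariance
$\varepsilon DL\Sigma L^{\mathsf T}D$. The off-diagonal entries tend to zero
by \eqref{eq:walks}. So asymptotic independence passes to step $j+1$, and the
limiting laws are those of the chain
\[
 \mu_{j+1}=\mu_j+\sqrt{\varepsilon\Gamma}\,(1-\mu_j^2)_+Z_j
\]
with independent standard normal $Z_j$. This is the Euler scheme for
$\mu(\gamma(t))$, with an error $O(\kappa^r)$ in its coefficient. By
Lemma~\ref{lem:ode}, the coefficient is Lipschitz in $t,\mu,d,\sigma^2$ near
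the exact solution. Gronwall's inequality shows that the chain converges to
$\mu(\gamma(t))$ in $L^2$, uniformly in time, as $r,k\to\infty$.

We need two traces. From \eqref{eq:resolvent},
$JC=cC+(\Xi/b+E)D$. Lemma~\ref{lem:free} gives, as $n\to\infty$,
\begin{align}
 N^{-1}\E\tr(\Sigma C)&\to(1+c)d,\label{eq:trace1}\\
 bN^{-1}\E\tr(JC\Sigma C)&\to
 bc\,\Gamma\,(d^2+\sigma^2)+(\Gamma-1-c)d+O(\kappa^{r/2}).\label{eq:trace2}
\end{align}
For \eqref{eq:trace2} we used
$\tr(\Xi D\Sigma C)=\tr(L\Sigma L^{\mathsf T}D)-\tr(\Sigma C)$, and
Cauchy--Schwarz for the term containing $E$.

The Gaussian vector $\zeta=\sum_j\zeta_j$ has covariance $\beta\Sigma$, so
\[
 Z_n(\beta)=e^{-\beta N/2}\,\E\prod_v2\cosh\zeta(v).
\]
Shifting $\zeta_j$ by the adapted vector $\varepsilon\Sigma m^j$ costs
relative entropy $\varepsilon\,\E\,m^j\cdot\Sigma m^j/2$. Put
$y=\sum_j(\zeta_j+\varepsilon\Sigma m^j)$. As in the formula of Bou\'e and
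Dupuis~\cite{BD}, the Gibbs variational principle gives
\[
 \log Z_n(\beta)\ge-\frac{\beta N}2+\E\sum_v\log(2\cosh y_v)
 -\frac\varepsilon2\sum_{j<k}\E\,m^j\cdot\Sigma m^j.
\]
Use $\log(2\cosh y)\ge h(m)+ym$, where $m$ is $m^k_v$ clipped to $[-1,1]$.
The clipping has a negligible effect on $y\cdot m^k$, because $\E|y|^2=O(N)$
and $\mu$ stays in $[-1,1]$. The martingale property gives
\[
 \E\,y\cdot m^k=\varepsilon\sum_{j<k}
 \E\bigl[\tr(\Sigma C)+m^j\cdot\Sigma m^j\bigr].
\]
Here $m^j\cdot\Sigma m^j=|m^j|^2+m^j\cdot Jm^j$. The expectation of the last
term starts at $(m_0^2-o(1))N$ and grows by $\varepsilon\,\E\tr(JC\Sigma C)$
at step $j$. That increment enters $\varepsilon\sum_j\E\,m^j\cdot Jm^j$ with
weight $b-\varepsilon$.

Insert \eqref{eq:trace1} and \eqref{eq:trace2}, let $n\to\infty$, and then
let $r,k\to\infty$. In the notation of the scalar process,
\[
 \liminf_{n\to\infty}\frac{\log Z_n(\beta)}N\ge
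 \E h\bigl(\mu(\gamma(\beta))\bigr)+\frac\beta2m_0^2
 +\frac12\int_0^\beta\Bigl(\dot\gamma d+c\bigl(d+b\dot\gamma\,\E D^2\bigr)\Bigr)dt.
\]
By \eqref{eq:ito}, the integrand is the time derivative of
$-2\,\E h(\mu)-G(bd)$. The right side therefore equals
$\varphi_\beta(m_0)=\Phi(\beta)$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}
\noindent\textbf{Dense orthogonal matrices.}\enspace
The prediction of~\cite{PP} also covers the sine model at the sizes for which
it has a Boolean eigenvector. Our upper bound uses the fact that the cube can
be cut into two weakly interacting halves in many ways. A dense matrix with
entries of comparable size has no such cuts, and our proof does not apply to
it.

\smallskip\noindent\textbf{Optimal signings.}\enspace
The choice of scales in Section~\ref{sec:jumps} gives no useful rate of
convergence. It would be interesting to know the order of the logarithm of
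the number of fully frustrated signings with exactly $F_n$ negative edges.

\end{document}
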